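\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amstext,amsfonts,amsthm,amssymb,bbm,hyperref}

\def\mes{\operatorname{mes}}
\def\Sym{\operatorname{Sym}}
\def\Res{\operatorname{Res}}
\def\gr{\operatorname{gr}}
\def\dist{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defin}{Definition}[section]
\newtheorem{qn}[defin]{Problem}
\newtheorem{rmk}[defin]{Remark}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem*{thm*}{Theorem}

\begin{document}

\title{Anderson localisation for nondeterministic ergodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a one-dimensional discrete Schr\"odinger operator with an arbitrary nondeterministic ergodic potential almost surely has pure point spectrum, with exponentially decaying eigenfunctions, on the set of energies at which the Lyapunov exponent is positive. We require a logarithmic moment, but no independence, mixing or regularity of the distribution. Thus the hypothesis under which Kotani excluded absolutely continuous spectrum also excludes singular continuous spectrum outside the zero set of the exponent. The result extends to matrix-valued potentials.

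If some finite block of a scalar potential is not determined by the remaining values, the exponent has finitely many zeros, and then the entire spectrum is pure point.

The proof has two ingredients. An argument with subharmonic functions shows that the past of the potential does not predict the decaying solutions, except at a set of energies of zero capacity. Near any other energy with positive exponent we obtain an exponential bound on the probability of non-Lyapunov behaviour, on an event on which a few ergodic averages are typical. The bound remains valid when the energy depends on the past.
\end{abstract}

\section{Introduction}

Let $(V_n)_{n \in \mathbb Z}$ be a stationary sequence of real symmetric $W \times W$ matrices. We realise it as the coordinate process on $\Omega = \Sym_W(\mathbb R)^{\mathbb Z}$, with distribution $\mathbb P$ and left shift $\mathbf T$. Consider the self-adjoint operator
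\[ (H\psi)(n) = \psi(n+1) + V_n \psi(n) + \psi(n-1) \]
in $\ell_2(\mathbb Z \to \mathbb C^W)$, and the symplectic transfer matrices
\[ T_n(z) = \left( \begin{array}{cc} z \mathbbm 1 - V_n & - \mathbbm 1 \\ \mathbbm 1 & 0 \end{array} \right)~, \quad \Phi_{b,a}(z) = T_b(z) \cdots T_{a+1}(z)~, \quad \Phi_n = \Phi_{n,0}~. \]
If $\psi$ is a formal solution of $H\psi = z\psi$ and $\Psi(n) = \binom{\psi(n+1)}{\psi(n)}$, then $\Psi(b) = \Phi_{b,a}(z)\Psi(a)$. Denote the singular values by $s_1 \geq \cdots \geq s_{2W}$. For each $z$, the limits
\[ \gamma_j(z) = \lim_{n \to \infty} \frac1n \log s_j(\Phi_n(z)) \]
exist almost surely and are non-random \cite{FK}, under the assumption (\ref{eq:assum}) below. Set
\[ \Gamma_k = \gamma_1 + \cdots + \gamma_k~, \quad \Gamma_0 = 0~, \quad \mathcal P = \{ E \in \mathbb R \, : \, \gamma_W(E) > 0 \}~. \]

Two general results describe the spectral type of $H$. The first is due to Kotani \cite{Kot84}, and in the discrete setting to Simon \cite{Sim83}. If a bounded scalar potential is nondeterministic, then $\mathcal P$ has full Lebesgue measure, and there is no absolutely continuous spectrum. The second is due to Simon \cite{Sim07} for $W=1$ and to Goldsheid and Sodin \cite{GS}, who work on the half-line, for general $W$. For any ergodic potential, the part of the spectral measure which lies in $\mathcal P$ is carried by a random set of zero logarithmic capacity, on which the transfer matrices behave atypically. Neither result separates pure point from singular continuous spectrum. The latter does occur in $\mathcal P$ for some deterministic potentials \cite{AS}.

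Anderson localisation has been established under more specific assumptions. After the first works \cite{GMP,KuS}, independent identically distributed potentials with singular distributions were treated in \cite{CKM}, and on the strip in \cite{KLS}. Spectral averaging \cite{DLS,Kot86,SW} applies when the conditional distribution of the potential at one or two sites, given all the other values, is absolutely continuous. Further results cover sufficiently regular functions of hyperbolic systems \cite{BS,ADZ2}, independent values with varying distributions \cite{GK2}, and potentials of Markov type \cite{Mar}. These arguments use either the regularity of the distribution or quantitative information about the dependence between the values.

The purpose of this paper is to show that nondeterminism alone implies localisation in $\mathcal P$.

\paragraph{Assumptions}
Throughout,
\begin{equation}\label{eq:assum}
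\text{$\mathbf T$ is ergodic and $\mathbb E \log_+ \|V_0\| < \infty$.}
\end{equation}
Let $\mathcal F_n$ be the $\sigma$-algebra generated by $(V_j)_{j \leq n}$, and let $\mathbb P_\omega$ be the conditional distribution of the \emph{future} $(V_j)_{j \geq 1}$ given the \emph{past} $\mathcal F_0$. A scalar potential is called nondeterministic if $V_1$ is not almost surely equal to a function of the past.

For $W > 1$ this condition is too weak, since the potential could be the direct sum of a random part and a deterministic one. A $W$-dimensional subspace of $\mathbb R^{2W}$ or $\mathbb C^{2W}$ is Lagrangian if the standard bilinear symplectic form vanishes on it. An example is the graph $\gr V = \{ \binom{u}{Vu} \}$ of a symmetric matrix. We call a set $\mathcal V \subset \Sym_W(\mathbb R)$ \emph{rich} if for every Lagrangian $F \subset \mathbb C^{2W}$ there is $V \in \mathcal V$ with $F \cap \gr V = \{0\}$. Our nondeterminism assumption is:
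\begin{equation}\label{eq:nondet}
\text{with positive probability, the support of the distribution of $V_1$ under $\mathbb P_\omega$ is rich.}
\end{equation}
For $W=1$, a set is rich if and only if it has at least two points. Hence \emph{in the scalar case (\ref{eq:nondet}) is exactly nondeterminism}.

\begin{rmk}
If $V \in \Sym_W(\mathbb R)$ and each of $A_1, \cdots, A_W \subset \mathbb R$ has at least two points, then $\{ V + \operatorname{diag}(v_1, \cdots, v_W) : v_i \in A_i \}$ is rich. Indeed, a symplectic shear reduces the claim to $V = 0$. The determinant expressing transversality to $F$ is then affine in each $v_i$. Its coefficients do not all vanish, because $F$ is transversal to one of the $2^W$ coordinate Lagrangian subspaces \cite[\S 41]{ArV}. In particular, (\ref{eq:nondet}) holds for any ergodic field on the strip perturbed by independent non-degenerate i.i.d.\ noise.
\end{rmk}

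\paragraph{Localisation}
The following is our main result. It is proved in Section~\ref{s:loc}.

\begin{thm}\label{thm:loc}
Assume (\ref{eq:assum}) and (\ref{eq:nondet}). There is a non-random Borel set $Q \subset \mathcal P$ of zero logarithmic capacity for which the following holds.

(a) Almost surely, for every $E \in \mathcal P \setminus Q$ and every formal solution $\psi \not\equiv 0$ of $H\psi = E\psi$,
\begin{equation}\label{eq:decay}
\limsup_{|n| \to \infty} \frac{\log \|\Psi(n)\|}{|n|} \leq 0 \quad \Longrightarrow \quad \limsup_{|n| \to \infty} \frac{\log \|\Psi(n)\|}{|n|} \leq - \gamma_W(E)~.
\end{equation}
For $W = 1$, such solutions satisfy $|n|^{-1} \log \|\Psi(n)\| \to -\gamma_1(E)$.

(b) Almost surely, $\mathbbm 1_Q(H) = 0$, and the range of $\mathbbm 1_{\mathcal P}(H)$ is spanned by eigenfunctions, which decay as in (a).

(c) Every point of $\mathcal P \setminus Q$ is the centre of an interval $I$ such that, for some $c > 0$, almost surely
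\[ \sup_{t \in \mathbb R} \big\| \big(e^{-itH} \mathbbm 1_I(H)\big)(n, 0) \big\| \leq C_\omega e^{-c|n|}~, \quad n \in \mathbb Z~. \]
\end{thm}

By reflection, it suffices that the reversed sequence $(V_{-n})$ satisfy (\ref{eq:nondet}). Here are three classes of scalar potentials to which the theorem applies.
\begin{itemize}
\item All ergodic potentials which take finitely many values and have positive entropy.
\item All ergodic Gaussian potentials whose spectral density has an integrable logarithm, however slowly the correlations decay.
\item The stationary extension of $V_n = f(2^n x \bmod 1)$, $n \geq 0$, for any non-constant measurable $f$ with $\log_+|f|$ integrable. Here the remote future is trivial, so the reversed sequence is nondeterministic. The doubling map can be replaced with any exact endomorphism.
\end{itemize}

\paragraph{Predictable energies}
For $E \in \mathcal P$, let
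\[ F^-(E) = \{ w \in \mathbb R^{2W} \, : \, \Phi_n(E) w \to 0 \text{ as } n \to +\infty\}~. \]
This subspace depends only on the future, and is almost surely Lagrangian. We call $E \in \mathcal P$ \emph{predictable} if, with positive probability, there exists a Lagrangian $F \subset \mathbb R^{2W}$, depending on the past, such that
\[ \mathbb P_\omega \big\{ F \cap F^-(E) \neq \{0\} \big\} > 0~. \]
From now on, $Q$ denotes the set of predictable energies.

\begin{thm}\label{thm:polar}
Assume (\ref{eq:assum}) and (\ref{eq:nondet}). Then $Q$ is a Borel set of zero logarithmic capacity.
\end{thm}

The proof, in Section~\ref{s:polar}, compares several futures attached to the same past. Kotani's argument uses a uniqueness theorem for boundary values, which excludes a set of Lebesgue measure zero. Such a set may still carry the spectral measure. We replace that theorem with the upper envelope theorem for subharmonic functions, which was applied to transfer matrices in \cite{Sim07,GS}. The resulting argument is akin to Gonchar's uniqueness theorems for rapidly approximable functions \cite{Gon}.

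We shall use the following known facts; see \cite{CS,CS2,KoS}, and \cite{GS} for the setting (\ref{eq:assum}). The functions $\Gamma_k$ are subharmonic, and almost surely
\begin{equation}\label{eq:cs}
\limsup_{n \to \infty} \frac1n \log \| \Phi_n(z)^{\wedge W} \| \leq \Gamma_W(z) \quad \text{for all } z \in \mathbb C~.
\end{equation}
The normalised eigenvalue counting measures of the restrictions $H_{[1,n]}$ almost surely converge weakly to the density of states $N(\cdot) = W^{-1} \mathbb E \operatorname{tr} \mathbbm 1_{(\cdot)}(H)(0,0)$, which obeys the Thouless formula
\begin{equation}\label{eq:thouless}
\Gamma_W(z) = W \int \log |z - E| \, dN(E)~, \quad z \in \mathbb C~.
\end{equation}
Since $\Gamma_W \geq 0$, the restrictions of $N$ to bounded sets have finite logarithmic energy. Thus $N$ vanishes on Borel sets of zero capacity.

\paragraph{Large deviations at an energy chosen by the past}
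Ergodic averages of a nondeterministic sequence may converge arbitrarily slowly, so one can not expect an estimate like that of Le Page \cite{LeP}. The next theorem, proved in Section~\ref{s:ld}, confines the slow convergence to an event which does not depend on the energy.

\begin{thm}\label{thm:ld}
Assume (\ref{eq:assum}). Let $E_0 \in \mathcal P \setminus Q$ and $0 < \epsilon \leq \gamma_W(E_0)/20$. There exist a compact interval $I$ centred at $E_0$ and $C, c > 0$ with the following property. For every $\theta > 0$ there are events $\Omega_L$, which almost surely occur for all sufficiently large $L$, such that
\begin{equation}\label{eq:ld}
\mathbb P \Big( \Omega_L \cap \Big\{ \log \| \Phi_{b,a}(E_*)^{\wedge W} \| \leq (b-a)(\Gamma_W(E_0) - 5\epsilon) \Big\} \Big) \leq C e^{-c(b-a)}
\end{equation}
whenever $-L \leq a < b \leq L$, $b - a \geq \theta L$, and $E_* : \Omega \to I$ is $\mathcal F_a$-measurable.
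\end{thm}

The first step of its proof is a conditional version of the uniform growth property of Furstenberg and Kifer \cite{FKi}. To deduce localisation, we adapt the elimination of double resonances from the single-scale proofs for independent potentials \cite{BDFGVWZ,JZ,GK1,MS}. In particular, the idea of testing the endpoints of the resonant intervals, and the final iteration, are taken from Macera and Sodin \cite{MS}. In our setting conditioning is possible in one direction of time only, and for this reason we use two different lengths.

\paragraph{Zeros of the Lyapunov exponent}
Theorem~\ref{thm:loc} makes no claim about the energies at which $\gamma_W = 0$. In the scalar case these can be discarded under a two-sided form of nondeterminism:
\begin{equation}\label{eq:twosided}
\text{for some $n$, $(V_1, \cdots, V_n)$ is not almost surely a function of $(V_j)_{j \notin [1,n]}$.}
\end{equation}
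This holds, for example, for finite Markov chains of positive entropy, for non-constant finite-range functions of i.i.d.\ sequences, and for the sum of any ergodic sequence and an independent non-degenerate i.i.d.\ one.

\begin{thm}\label{thm:zeros}
Let $W = 1$, and assume (\ref{eq:assum}) and (\ref{eq:twosided}). Then $\mathbb R \setminus \mathcal P$ is finite.
\end{thm}

The proof, in Section~\ref{s:zeros}, rests on the invariance principle of Ledrappier \cite{Led}. Avila, Damanik and Zhang \cite{ADZ1} used this principle to the same end for hyperbolic systems. Since (\ref{eq:twosided}) implies (\ref{eq:nondet}), and $N$ has no atoms, we obtain:

\begin{cor}\label{cor:full}
Let $W = 1$, and assume (\ref{eq:assum}) and (\ref{eq:twosided}). Then almost surely $H$ has pure point spectrum, and every eigenpair $(E, \psi)$ satisfies $|n|^{-1} \log \|\Psi(n)\| \to - \gamma_1(E) < 0$.
\end{cor}

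We do not know whether (\ref{eq:twosided}) can be replaced here with (\ref{eq:nondet}). We also do not address the positivity of $\gamma_W$ for $W > 1$.

\begin{qn}
Is there a nondeterministic scalar potential for which $N\{ \gamma_1 = 0 \} > 0$?
\end{qn}

\section{Proof of Theorem~\ref{thm:loc}}\label{s:loc}

In this section we assume Theorems~\ref{thm:polar} and \ref{thm:ld}. The Birkhoff theorem, applied to $\mathbf T$ and to $\mathbf T^{-1}$, shows that for any integrable $f$ almost surely
\begin{equation}\label{eq:birk}
\max_{-L \leq a \leq b \leq L} \Big| \sum_{a < j \leq b} f(\mathbf T^j \omega) - (b-a)\, \mathbb E f \Big| = o(L)~, \quad L \to \infty~.
\end{equation}
Fix $E_0 \in \mathcal P \setminus Q$, and write $\gamma = \gamma_W(E_0)$, $\Gamma = \Gamma_W(E_0)$. Let $0 < \epsilon \leq \min(1, \gamma)/20$, and take $I, C, c$ from Theorem~\ref{thm:ld}. We are free to shrink $I$, and assume that $I \subset [E_0 - 1, E_0 + 1]$. The variables
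\begin{equation}\label{eq:g}
g_j = W \log (2 + |E_0| + \|V_j\|)
\end{equation}
are integrable, and $\|T_j(E)^{\pm 1}\|^W \leq e^{g_j}$ for $|E - E_0| \leq 1$. By (\ref{eq:birk}), $\max_{|j| \leq L} g_j = o(L)$.

\begin{lemma}\label{l:upper}
If $I$ is short enough, then almost surely
\[ \log \| \Phi_{b,a}(E)^{\wedge k} \| \leq (b-a)(\Gamma_k(E_0) + \epsilon) + o(L)~, \]
uniformly in $0 \leq k \leq W$, $E \in I$ and $-L \leq a \leq b \leq L$.
\end{lemma}

\begin{proof}
Choose $m$ such that $\mathbb E \log \|\Phi_m(E_0)^{\wedge k}\| < m (\Gamma_k(E_0) + \epsilon)$ for all $k$. By dominated convergence, for short $I$ the same bound holds for the expectation of $f_k = \max_{E \in I} \log \|\Phi_m(E)^{\wedge k}\| \geq 0$. Cut $(a,b]$ at the points of a residue class modulo $m$, use submultiplicativity, and average over the $m$ classes. This gives
\[ \log \| \Phi_{b,a}(E)^{\wedge k} \| \leq \frac1m \sum_{a \leq j < b} f_k(\mathbf T^j \omega) + 2m \max_{|j| \leq L} g_j~, \]
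and it remains to apply (\ref{eq:birk}).
\end{proof}

\begin{lemma}\label{l:three}
For symplectic matrices $A, B$ and a unit vector $w \in \mathbb C^{2W}$,
\[ \| (AB)^{\wedge W} \| \leq \|Aw\| \, \|A^{\wedge (W-1)}\| \, \|B^{\wedge W}\| + \|B^{-1} w\| \, \|A^{\wedge W}\| \, \|B^{\wedge (W-1)}\|~. \]
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection of $\bigwedge^W \mathbb C^{2W}$ onto the subspace of vectors of the form $w \wedge \zeta$. Then $\|A^{\wedge W} P\| \leq \|Aw\| \|A^{\wedge(W-1)}\|$. For a unit vector $\eta$,
\[ \|(1 - P) B^{\wedge W} \eta\| = \| w \wedge B^{\wedge W} \eta \| = \| B^{\wedge (W+1)} (B^{-1} w \wedge \eta) \| \leq \|B^{\wedge (W+1)}\| \, \|B^{-1} w\|~. \]
Here $\|B^{\wedge(W+1)}\| = \|B^{\wedge(W-1)}\|$, since $s_W(B) s_{W+1}(B) = 1$. Now insert $P + (1-P)$ between $A^{\wedge W}$ and $B^{\wedge W}$.
\end{proof}

Call a site $n$ \emph{$(E,\ell)$-singular} if some formal solution $\psi \not\equiv 0$ of $H\psi = E\psi$ satisfies
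\[ \max_\pm \|\Psi(n \pm \ell)\| \leq e^{(\gamma - 13\epsilon)\ell} \|\Psi(n)\|~. \]
Set $\lambda = 2 \mathbb E g_0 + 1$, $\kappa = \min(1, c/\lambda)$ and $\theta = \kappa \epsilon/8$. Recall that $c$ does not depend on $\theta$.

\begin{lemma}\label{l:double}
Almost surely the following holds for all sufficiently large $L$. Let
\[ \theta L \leq \ell' \leq \kappa \ell~, \qquad -L \leq n - \ell~, \qquad n + \ell \leq n' - \ell'~, \qquad n' + \ell' \leq L~. \]
Then there is no $E \in I$ for which $n$ is $(E, \ell)$-singular and $n'$ is $(E, \ell')$-singular.
\end{lemma}

\begin{proof}
We consider only intervals $(a,b]$ with $-L \leq a < b \leq L$ and $b - a \geq \theta L$. Let
\[ \Res(a,b) = \left\{ E \in I \, : \, \| \Phi_{b,a}(E)^{\wedge W} \|_{\mathrm{HS}} \leq e^{(b-a)(\Gamma - 5\epsilon)} \right\}~. \]
The square of the Hilbert--Schmidt norm is a polynomial in $E$ of degree at most $4WL$. Hence $\Res(a,b)$ has at most $5WL$ connected components, each of which is a closed interval or a point. Their left endpoints, listed in increasing order and padded with $E_0$, are $\mathcal F_b$-measurable random variables. We claim that almost surely the next three properties hold for large $L$.

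\smallskip
(i) \emph{$\mes \Res(a,b) \leq e^{-c(b-a)/2}$ for all $(a,b]$.} By (\ref{eq:ld}) with constant $E_*$ and the Fubini theorem, $\mathbb E [ \mathbbm 1_{\Omega_L} \mes \Res(a,b) ] \leq 2C e^{-c(b-a)}$. By the Markov inequality, the probability that $\Omega_L$ occurs and (i) fails is $O(L^2 e^{-c\theta L/2})$. This is summable in $L$, and $\Omega_L$ occurs for all large $L$.

\smallskip
(ii) \emph{If $b \leq a'$, then no left endpoint of a component of $\Res(a,b)$ lies in $\Res(a',b')$.} These endpoints are $\mathcal F_{a'}$-measurable, so (\ref{eq:ld}) applies to each of them on $(a',b']$. Thus the probability that $\Omega_L$ occurs and (ii) fails is $O(L^5 e^{-c\theta L})$, which is again summable.

\smallskip
(iii) \emph{Let $s \geq \theta L$, $[j-s, j+s] \subset [-L,L]$ and $E \in I$. If $j$ is $(E,s)$-singular, then $\Res(j-s, j+s)$ contains every $E' \in I$ with $|E' - E| \leq e^{-\lambda s}$.} Apply Lemma~\ref{l:three} to $A = \Phi_{j+s,j}(E)$, $B = \Phi_{j,j-s}(E)$ and $w = \Psi(j)/\|\Psi(j)\|$. By Lemma~\ref{l:upper} and the identity $\gamma + \Gamma_{W-1}(E_0) = \Gamma$,
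\[ \log \| \Phi_{j+s,j-s}(E)^{\wedge W} \| \leq s(2\Gamma - 11\epsilon) + o(L)~. \]
By (\ref{eq:birk}), the derivative of this matrix in $E$ is bounded in norm on $I$ by
\[ 2Ws \exp \Big( \sum_{j-s < i \leq j+s} g_i \Big) \leq e^{\lambda s}~. \]
Thus replacing $E$ with $E'$ changes the matrix by at most $1$ in norm. Since $2\Gamma > 11\epsilon$, the Hilbert--Schmidt norm at $E'$ is at most $e^{s(2\Gamma - 10\epsilon)}$ for large $L$.

\smallskip
Now suppose that both $n$ and $n'$ are singular at $E$. By (iii), $E \in \Res(n-\ell, n+\ell)$. Let $E_*$ be the left endpoint of its component. By (i), $|E_* - E| \leq e^{-c\ell} \leq e^{-\lambda \ell'}$. By (iii) again, $E_* \in \Res(n'-\ell', n'+\ell')$. This contradicts (ii).
\end{proof}

We turn to the decay of solutions. Let $E \in I$, and let $\psi \not\equiv 0$ be a formal solution. Suppose that, for $\tau = 0$ or $\tau = \epsilon$, the function $f(j) = e^{-\tau |j|} \|\Psi(j)\|$ attains its maximum at a point $n_\psi$. We claim that
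\begin{equation}\label{eq:sule}
f(n) \leq e^{-\beta |n - n_\psi|} f(n_\psi) \quad \text{for} \quad |n - n_\psi| \geq \max(|n_\psi|, r_0)~,
\end{equation}
where $\beta = (\gamma - 14\epsilon)(1 - 2\epsilon) > \epsilon$, and $r_0 = r_0(\omega)$ is almost surely finite and does not depend on $E$ or $\psi$.

Let $r = |n - n_\psi|$, $L = 4r$, $\ell = \lfloor \epsilon r \rfloor$ and $\ell' = \lfloor \kappa \ell \rfloor$. Then $\ell' \geq \theta L$ for large $r$. The site $n_\psi$ is $(E,s)$-singular for every $s$, because $\tau \leq \gamma - 13\epsilon$. Apply Lemma~\ref{l:double} twice, with $n_\psi$ first as the left site and then as the right one. We find that
\[ \begin{split}
&\text{no $j$ with $2\ell \leq j - n_\psi \leq 2r$ is $(E, \ell')$-singular,} \\
&\text{no $j$ with $2\ell \leq n_\psi - j \leq 2r$ is $(E, \ell)$-singular.}
\end{split} \]
Let $s = \ell'$ if $n > n_\psi$, and $s = \ell$ otherwise. For $j$ in the corresponding range,
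\[ f(j) \leq e^{-(\gamma - 14\epsilon)s} \max_\pm f(j \pm s)~. \]
Starting from $j = n$, this inequality can be applied at least $(r - 2\ell)/s$ times. This proves (\ref{eq:sule}).

\medskip
To prove (a), let $k, i \geq 20$ be integers, and let $\epsilon = 1/k$. Each point $E_0$ of the set
\[ \{ E \in \mathcal P \setminus Q \, : \, i/k \leq \gamma_W(E) < (i+1)/k \} \]
is the centre of an interval $I$ as above. By the Lindel\"of theorem, countably many of these intervals cover the set. Intersect the corresponding events of full probability, over all $k$ and $i$. For every $E \in \mathcal P \setminus Q$ and every large $k$, $E$ lies in one of the chosen intervals, with $|\gamma_W(E_0) - \gamma_W(E)| < \epsilon$. If $\psi$ satisfies the assumption in (\ref{eq:decay}), then (\ref{eq:sule}) applies with $\tau = \epsilon$ and gives
\[ \limsup_{|n| \to \infty} |n|^{-1} \log \|\Psi(n)\| \leq -\beta + \epsilon~. \]
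For $W = 1$, a transfer matrix and its inverse have the same norm, so Lemma~\ref{l:upper} also gives $\liminf |n|^{-1} \log \|\Psi(n)\| \geq -\gamma_1(E_0) - \epsilon$. Letting $k \to \infty$, we obtain (a).

By Theorem~\ref{thm:polar}, $N(Q) = 0$. Hence $\mathbb E \operatorname{tr} \mathbbm 1_Q(H)(n,n) = 0$ for all $n$, and $\mathbbm 1_Q(H) = 0$ almost surely. By Schnol's lemma (see e.g.\ \cite{Han}), the spectral measures are carried by the energies which admit a non-zero polynomially bounded solution. By (a), all such energies in $\mathcal P \setminus Q$ are eigenvalues. This proves (b).

For (c), fix one interval $I$ as above. By Schnol's lemma and (\ref{eq:sule}), the range of $\mathbbm 1_I(H)$ has an orthonormal basis of eigenfunctions $\psi_k$. Apply (\ref{eq:sule}) to them with $\tau = 0$, and write $n_k = n_{\psi_k}$. For large $R$, each $\psi_k$ with $|n_k| \leq R$ has at least half of its mass in $[-2R, 2R]$, so there are at most $2W(4R+1)$ such $k$. Let $|n| \geq 2r_0$. If $|n_k| \leq |n|/2$, then $\|\psi_k(n)\| \leq e^{-\beta |n|/2}$; otherwise, $\|\psi_k(0)\| \leq e^{-\beta |n_k|}$. Therefore
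\[ \sum_k \|\psi_k(0)\| \, \|\psi_k(n)\| \leq C_\omega |n| e^{-\beta |n|/2}~, \]
which implies (c). \qed

\section{Proof of Theorem~\ref{thm:polar}}\label{s:polar}

For a $W$-dimensional subspace $F$, let $\xi(F)$ be the wedge product of the vectors of an orthonormal basis of $F$. It is defined up to a factor of modulus one. The function
\[ \delta(F, F') = \| \xi(F) \wedge \xi(F') \| \]
is continuous, and vanishes exactly when $F \cap F' \neq \{0\}$.

Let $E \in \mathcal P$. Call a future \emph{$E$-regular} if $\log \|T_n(E)\| = o(n)$ and $n^{-1} \log s_j(\Phi_n(E)) \to \gamma_j(E)$ for all $j$. For each $E$, this holds almost surely. Consider an $E$-regular future, and let $F_n^-$ be the span of the right singular vectors of $\Phi_n = \Phi_n(E)$ belonging to the $W$ smallest singular values. For a unit vector $u \in F_{n+1}^-$,
\[ s_W(\Phi_n) \dist(u, F_n^-) \leq \|\Phi_n u\| \leq \|T_{n+1}\| \, s_W(\Phi_{n+1})^{-1}~. \]
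Thus the subspaces $F_n^-$ converge. By the Oseledec--Ruelle theorem \cite{Rue} the limit is $F^-(E)$, and we have
\begin{equation}\label{eq:rate}
\min_\pm \| \xi(F_n^-) \pm \xi(F^-(E)) \| \leq e^{-2\gamma_W(E) n + o(n)}~.
\end{equation}
The subspace $F^-(E)$ is Lagrangian, since $\Phi_n$ preserves the symplectic form.

Define
\begin{equation}\label{eq:alpha}
\alpha_r(\omega, E) = \sup_F \mathbb P_\omega \{ \delta(F, F^-(E)) < r \}~, \qquad \alpha(\omega, E) = \lim_{r \to +0} \alpha_r(\omega, E)~,
\end{equation}
where $F$ runs over the real Lagrangian subspaces. The probability is lower semicontinuous in $F$, so the supremum can be taken over a countable dense set. Hence $\alpha$ is jointly measurable. Taking a limit point, as $r \to +0$, of subspaces which nearly attain the supremum, we see that
\[ \alpha(\omega, E) = \max_F \mathbb P_\omega \big\{ F \cap F^-(E) \neq \{0\} \big\}~. \]
In particular, $Q = \{ E \in \mathcal P : \mathbb E \, \alpha(\cdot, E) > 0 \}$ is a Borel set.

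\begin{lemma}\label{l:01}
If $E \in Q$, then $\alpha(\omega, E) = 1$ almost surely.
\end{lemma}

\begin{proof}
We omit $E$ from the notation. Almost every past has the following two properties. First, for all $n$, under $\mathbb P_\omega$ the conditional distribution of $(V_j)_{j > n}$ given $V_1, \cdots, V_n$ is $\mathbb P_{\mathbf T^n \omega}$. Second, $\mathbb P_\omega$-almost surely $n^{-1} \sum_{j=1}^n \alpha(\mathbf T^j \omega) \to \mathbb E \alpha$.

Fix such a past with $\alpha > 0$, and a Lagrangian $F$ for which the event $B = \{ F \cap F^- \neq \{0\} \}$ has $\mathbb P_\omega(B) > 0$. The matrix $\Phi_n$ maps $F^-$ to the corresponding subspace of the shifted sequence, whereas $\Phi_n F$ is a Lagrangian subspace determined by $V_1, \cdots, V_n$. Therefore
\[ \mathbb P_\omega (B \mid V_1, \cdots, V_n) \leq \alpha(\mathbf T^n \omega)~. \]
By L\'evy's zero--one law, the left-hand side tends to $1$ almost everywhere on $B$. Hence $\alpha(\mathbf T^n \omega) \to 1$ there, and the second property yields $\mathbb E \alpha = 1$.
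\end{proof}

Let $\mathcal L$ be the projective variety of Lagrangian subspaces of $\mathbb C^{2W}$, and let
\[ \mathcal Z_p = \big\{ (F_1, \cdots, F_p) \in \mathcal L^p \, : \, \exists F \in \mathcal L \,\,\, \forall i \,\,\, F \cap F_i \neq \{0\} \big\}~. \]
This set is the projection of a closed subvariety of $\mathcal L \times \mathcal L^p$, and is therefore Zariski closed. It is non-empty and invariant under complex conjugation. It is also invariant under any linear map which permutes the Lagrangian subspaces, for example under $S(z) \binom{u}{w} = \binom{u}{zu - w}$.

Suppose that $Q$ has positive capacity. Then it carries a compactly supported probability measure $\mu$ of finite logarithmic energy. Sample a past, and then an infinite sequence of independent futures $V^{(1)}, V^{(2)}, \cdots$ with distribution $\mathbb P_\omega$. Each of these futures has the same distribution as $(V_j)_{j \geq 1}$. We mark the objects related to $V^{(i)}$ by the superscript $(i)$. By Lemma~\ref{l:01} and the Fubini theorem, almost surely
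\begin{equation}\label{eq:inZ}
\text{for $\mu$-almost every $E$, all $V^{(i)}$ are $E$-regular and $\big(F^{-,(i)}(E)\big)_{i \leq p} \in \mathcal Z_p$ for all $p$.}
\end{equation}
Also, the matrices $V_1^{(i)}$ are almost surely dense in the support of their conditional distribution. Transversality is an open condition and $\mathcal L$ is compact. Hence (\ref{eq:nondet}) implies that with positive probability
\begin{equation}\label{eq:notinZ}
(\gr V_1^{(1)}, \cdots, \gr V_1^{(p)}) \notin \mathcal Z_p \quad \text{for some $p$.}
\end{equation}
Fix a realisation which satisfies (\ref{eq:inZ}) and (\ref{eq:notinZ}). We may assume that for each of the futures (\ref{eq:cs}) holds, the averages of $\log_+ \|V_j^{(i)}\|$ are bounded, and the eigenvalue counting measures converge to $N$. The rest of the argument is deterministic.

By (\ref{eq:notinZ}), there is a polynomial $D(\xi_1, \cdots, \xi_p)$, homogeneous of degree $d_i$ in $\xi_i \in \bigwedge^W \mathbb C^{2W}$, which vanishes on $\mathcal Z_p$ and does not vanish at $(\xi(\gr V_1^{(i)}))_{i \leq p}$. Since $\mathcal Z_p$ is invariant under conjugation, we can take $D$ with real coefficients. Since $\mathcal Z_p$ is non-empty, $d = \sum_i d_i \geq 1$. (For $W = 1$ one simply takes two futures with different values of $V_1$, and $D = \xi_1 \wedge \xi_2$ is their Wronskian.) Let $G = \{ \binom0w \}$, and set
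\[ \xi_n^{(i)}(z) = \big( S(z) \Phi_n^{(i)}(z)^{-1} \big)^{\wedge W} \xi(G)~, \qquad u_n(z) = \frac{1}{dn} \log \big| D(\xi_n^{(1)}(z), \cdots, \xi_n^{(p)}(z)) \big|~. \]
The vectors $\xi_n^{(i)}(z)$ are polynomials in $z$ with real coefficients. Thus the functions $u_n$ are subharmonic, $u_n(\bar z) = u_n(z)$, and the sequence is locally uniformly bounded from above. A symplectic matrix has the same singular values as its inverse, so (\ref{eq:cs}) gives
\begin{equation}\label{eq:u-upper}
u(z) \overset{\operatorname{def}}= \limsup_{n \to \infty} u_n(z) \leq \Gamma_W(z)~, \quad z \in \mathbb C~.
\end{equation}

We claim that equality holds at $z = iR$ for large $R$. Consider one of the futures. A solution with $\Psi(n) \in G$ satisfies $\psi(j+1) = m_j \psi(j)$, where
\[ m_n = 0~, \qquad m_{j-1} = (z - V_j - m_j)^{-1}~. \]
As $\|(z - V_j)^{-1}\| \leq 1/R$, induction shows that $\|m_j\| \leq 1/(R-1)$ for $R \geq 2$. Since $\psi(0) = (z - V_1 - m_1)\psi(1)$, we have
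\[ S(z) \Phi_n(z)^{-1} G = \gr(V_1 + m_1)~. \]
For large $R$ this subspace is close to $\gr V_1$, uniformly in $n$. By the choice of $D$,
\[ \big| D(\xi_n^{(1)}(z), \cdots, \xi_n^{(p)}(z)) \big| \geq c' \prod_i \| \xi_n^{(i)}(z) \|^{d_i}~, \]
where $c' > 0$ does not depend on $n$. One of the coordinates of $(\Phi_n(z)^{-1})^{\wedge W} \xi(G)$ is, up to sign, the determinant of the map $\psi(n) \mapsto \psi(0)$, namely
\[ \prod_{j=1}^n \det(z - V_j - m_j) = \det(z - H_{[1,n]})~. \]
The function $E \mapsto \log|z - E|$ is continuous and bounded from below on $\mathbb R$. Hence the convergence of the counting measures and (\ref{eq:thouless}) imply that $\liminf n^{-1} \log \|\xi_n^{(i)}(z)\| \geq \Gamma_W(z)$. This proves the claim.

By the Brelot--Cartan theorem \cite[Theorem 3.4.3]{Ran}, the upper semicontinuous regularisation $u^*$ of $u$ is subharmonic, and $u = u^*$ outside a set of zero capacity. Since $\Gamma_W$ is upper semicontinuous, (\ref{eq:u-upper}) gives $u^* \leq \Gamma_W$, with equality at $iR$. By (\ref{eq:thouless}), $\Gamma_W$ is harmonic in the upper half-plane, so $u^* = \Gamma_W$ there by the maximum principle. By symmetry the same holds in the lower half-plane. Two subharmonic functions which agree almost everywhere coincide. As $\mu$ vanishes on sets of zero capacity, we conclude that
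\begin{equation}\label{eq:u-equal}
u(E) = \Gamma_W(E) \quad \text{for $\mu$-almost every $E$.}
\end{equation}

On the other hand, let $E$ be as in (\ref{eq:inZ}). The largest singular value of $(\Phi_n^{-1})^{\wedge W}$ is $s_1 \cdots s_W$, and its left singular vector is $\xi(F_n^-)$. The second singular value is smaller by the factor $s_W^2$. Together with (\ref{eq:rate}), this gives
\[ \xi_n^{(i)}(E) = c_n^{(i)} \, \xi\big(S(E) F^{-,(i)}(E)\big) + O\big( e^{(\Gamma_W(E) - 2\gamma_W(E)) n + o(n)} \big)~, \quad |c_n^{(i)}| \leq e^{\Gamma_W(E) n + o(n)}~. \]
By (\ref{eq:inZ}), $D$ vanishes at the tuple of main terms. Therefore
\[ u(E) \leq \Gamma_W(E) - \frac{2\gamma_W(E)}{d} < \Gamma_W(E)~, \]
in contradiction with (\ref{eq:u-equal}). \qed

\section{Proof of Theorem~\ref{thm:ld}}\label{s:ld}

Write $\Gamma = \Gamma_W(E_0)$, and define $g_j$ by (\ref{eq:g}). For a real Lagrangian subspace $F$, let
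\[ \sigma(\Phi, F) = \log \| \Phi^{\wedge W} \xi(F) \|~. \]
Then $\sigma(\Phi' \Phi, F) = \sigma(\Phi', \Phi F) + \sigma(\Phi, F)$, and $\sigma(T_j(E), F) \geq -g_j$ for $|E - E_0| \leq 1$. Choose $M \geq \Gamma$ such that $\mathbb E (g_0 - M)_+ < \epsilon$, and let $\eta = \epsilon/(6M)$.

\begin{lemma}\label{l:q}
There exist $m \geq 1$ and a compact interval $I \subset [E_0 - 1, E_0 + 1]$ centred at $E_0$ such that
\[ q(\omega) = \sup_{E \in I} \, \sup_F \, \mathbb P_\omega \big\{ \sigma(\Phi_m(E), F) < m(\Gamma - 2\epsilon) \big\} \]
satisfies $\mathbb E q < \eta$.
\end{lemma}

\begin{proof}
The function $q$ is measurable for the same reason as $\alpha_r$ in (\ref{eq:alpha}). First consider $E = E_0$. The top right singular vector of $\Phi_m^{\wedge W}$ is $\xi((F_m^-)^\perp)$, whence
\[ \sigma(\Phi_m, F) \geq \log \|\Phi_m^{\wedge W}\| + \log \delta(F, F_m^-)~. \]
Let $A_m$ be the event on which
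\[ \log \|\Phi_m^{\wedge W}\| \geq m(\Gamma - \epsilon/2) \quad \text{and} \quad \min_\pm \|\xi(F_m^-) \pm \xi(F^-)\| \leq e^{-\epsilon m/2}~. \]
By (\ref{eq:rate}), $\mathbb P(A_m) \to 1$. Let $r_m = 2e^{-\epsilon m/2}$. On $A_m$, every $F$ with $\delta(F, F^-) \geq r_m$ satisfies $\sigma(\Phi_m, F) \geq m(\Gamma - \epsilon)$. Since $E_0 \notin Q$, we have $\mathbb E \, \alpha_{r_m}(\cdot, E_0) \to 0$. Thus we can fix $m$, and then $K$, so that
\[ \mathbb E \, \alpha_{r_m}(\cdot, E_0) + \mathbb P(A_m^c) + \mathbb P(B^c) < \eta~, \quad \text{where} \quad B = \Big\{ \max_{1 \leq j \leq m} \|V_j\| \leq K \Big\}~. \]
By uniform continuity, if $I$ is short enough, then on $B$
\[ |\sigma(\Phi_m(E), F) - \sigma(\Phi_m(E_0), F)| \leq \epsilon m \]
for all $E \in I$ and all $F$. Hence $q(\omega) \leq \alpha_{r_m}(\omega, E_0) + \mathbb P_\omega(A_m^c) + \mathbb P_\omega(B^c)$, and the lemma follows.
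\end{proof}

Given $\theta > 0$, let $\Omega_L$ be the event on which
\begin{equation}\label{eq:OmegaL}
\sum_{a \leq j < b} q(\mathbf T^j \omega) \leq 2\eta(b-a) \quad \text{and} \quad \sum_{a < j \leq b} (g_j - M)_+ \leq \epsilon (b-a)
\end{equation}
for all $-L \leq a < b \leq L$ with $b - a \geq \theta L$. By (\ref{eq:birk}), almost surely $\Omega_L$ occurs for all large $L$.

Fix $a$, $b$ and $E_*$ as in the theorem, and let $\ell = b - a$. By adjusting $C$ we may assume that $\ell > 4Mm/\epsilon$. Let $k = \lfloor \ell/m \rfloor - 1$, and fix a Lagrangian subspace $G$. For $0 \leq r < m$ and $0 \leq i < k$, put $t = t(r,i) = a + r + im$. Call the block $(t, t+m] \subset (a,b]$ \emph{bad} if
\[ \sigma\big( \Phi_{t+m,t}(E_*), \, \Phi_{t,a}(E_*) G \big) < m(\Gamma - 2\epsilon)~, \]
and \emph{good} otherwise. Let $\chi_{r,i}$ be the indicator of the event that the block is bad. It is $\mathcal F_{t+m}$-measurable. Both $E_*$ and $\Phi_{t,a}(E_*) G$ are $\mathcal F_t$-measurable, so
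\[ \mathbb E [\chi_{r,i} \mid \mathcal F_t] \leq q(\mathbf T^t \omega)~. \]
By the Azuma inequality, outside an event of probability at most $m e^{-\eta^2 k/2}$ we have
\begin{equation}\label{eq:azuma}
\sum_{i < k} \chi_{r,i} \leq \sum_{i < k} q(\mathbf T^{t(r,i)} \omega) + \eta k \quad \text{for all } 0 \leq r < m~.
\end{equation}

Suppose that (\ref{eq:OmegaL}) and (\ref{eq:azuma}) both hold. By the first inequality in (\ref{eq:OmegaL}), for some $r$ the sum on the right-hand side of (\ref{eq:azuma}) is at most $2\eta\ell/m$. For this $r$ there are at most $3\eta\ell/m$ bad blocks. Hence the number $s$ of sites of $(a,b]$ which are not covered by the good blocks is at most $3\eta\ell + 2m$. Each of these sites contributes at least $-g_j \geq -M - (g_j - M)_+$ to $\sigma(\Phi_{b,a}(E_*), G)$. Therefore
\[ \begin{split}
\log \|\Phi_{b,a}(E_*)^{\wedge W}\| \geq \sigma(\Phi_{b,a}(E_*), G) &\geq (\ell - s)(\Gamma - 2\epsilon) - Ms - \epsilon \ell \\
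&\geq \ell(\Gamma - 3\epsilon) - 2Ms \\
&\geq \ell(\Gamma - 4\epsilon) - 4Mm > \ell(\Gamma - 5\epsilon)~.
\end{split} \]
Thus the probability in (\ref{eq:ld}) is at most $m e^{-\eta^2 k/2}$. This proves the theorem with $c = \eta^2/(2m)$; neither $c$ nor $C$ depends on $\theta$. \qed

\section{Proof of Theorem~\ref{thm:zeros}}\label{s:zeros}

We use the following result of Ledrappier \cite{Led}; see also \cite{AV}.

\begin{thm*}[Ledrappier]
Let $\mathbf T$ be an invertible ergodic transformation, and let $A : \Omega \to \operatorname{SL}_2(\mathbb R)$ be a cocycle with $\mathbb E \log \|A\| < \infty$ and zero Lyapunov exponent. Let $\mathcal B$ be a $\sigma$-algebra such that $A$ is $\mathcal B$-measurable, $\mathbf T^{-1} \mathcal B \subset \mathcal B$, and the $\sigma$-algebras $\mathbf T^n \mathcal B$ generate the full one. Then any measurable family of probability measures $\nu_\omega$ on the real projective line with $A(\omega) \nu_\omega = \nu_{\mathbf T \omega}$ is almost surely equal to a $\mathcal B$-measurable family.
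\end{thm*}

Suppose that $\gamma_1(E) = 0$. An invariant family for $A = T_1(E)$ exists by the Krylov--Bogolyubov argument \cite[\S 1.5]{ArL}. Write $\nu_a = \nu_{\mathbf T^a \omega}$, so that $\Phi_{b,a}(E) \nu_a = \nu_b$. Apply the theorem to the cocycle and to its inverse. We find that almost surely
\begin{equation}\label{eq:both}
\text{$\nu_a$ is a function of $(V_j)_{j \leq a}$, and also a function of $(V_j)_{j > a}$.}
\end{equation}

The next construction does not depend on $E$. Let $n$ be as in (\ref{eq:twosided}). For each $k \geq 0$, let $V^{(k)}$ be obtained from $V$ by resampling the block $(kn, (k+1)n]$ from its conditional distribution given the remaining values of $V$. We do this independently for different $k$, conditionally on $V$. Each $V^{(k)}$ has distribution $\mathbb P$. By (\ref{eq:twosided}) and the Poincar\'e recurrence theorem for $\mathbf T^n$, there are $k_1 < k_2 < k_3 < k_4$ for which the event
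\[ B = \{ V^{(k_i)} \neq V \text{ for } i = 1, 2, 3, 4 \} \]
has positive probability. For $X \subset \{1,2,3,4\}$, let $V^X$ be obtained from $V$ by inserting the resampled blocks with numbers $k_i$, $i \in X$, and let $\Phi^X$ be its transfer matrices. Put $a = (k_2 + 1)n$ and $b = (k_4 + 1)n$, and define
\[ M_X = \Phi^X_{a,0} \, \Phi_{a,0}^{-1} \quad (X \subset \{1,2\})~, \qquad M_Y = \Phi_{b,a}^{-1} \, \Phi^Y_{b,a} \quad (Y \subset \{3,4\})~. \]
Then $M_{\{1,2\}} = M_{\{2\}} M_{\{1\}}$ and $M_{\{3,4\}} = M_{\{4\}} M_{\{3\}}$. Finally, let
\[ R(E) = \prod_{\varnothing \neq X \subset \{1,2\}} \,\, \prod_{\varnothing \neq Y \subset \{3,4\}} \det \big( M_X(E) M_Y(E) - M_Y(E) M_X(E) \big)~. \]
This is a random polynomial whose degree is bounded by a non-random constant. Recall that the commutator of two $2 \times 2$ matrices is singular if and only if they have a common eigenvector in $\mathbb C^2$.

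We claim that if $\gamma_1(E) = 0$, then $R(E) = 0$ almost surely. By (\ref{eq:both}), the sequences $V$ and $V^{(k)}$ have the same measures $\nu_{kn}$ and $\nu_{(k+1)n}$. Hence the transfer matrix of each resampled block also maps the former to the latter. Consequently, all the matrices $M_X$ and $M_Y$ preserve $\nu_a$. The stabiliser of a probability measure on the projective line is either conjugate to a subgroup of $\operatorname{SO}(2)$, or preserves a set of one or two points \cite{Fur}. In both cases it has a subgroup of index at most two whose elements share an eigenvector in $\mathbb C^2$. By the two product relations, this subgroup contains some $M_X$ and some $M_Y$ with $X, Y \neq \varnothing$. This proves the claim.

It remains to show that $R \not\equiv 0$ on $B$, since then the number of zeros of $\gamma_1$ does not exceed the bound on the degree. Fix a realisation in $B$ and a non-empty $Y$, and let $E \to +\infty$. Let $\psi$ and $\psi'$ be the solutions for $V$ and $V^Y$ with the same data $w = \binom{w_1}{w_0}$ at $a$, and suppose that $w_1 = 1$, $|w_0| \leq 1$. For $a < j \leq b$, both $\psi(j)$ and $\psi'(j)$ are equal to $E^{j-a-1}(1 + O(1/E))$, uniformly in $w_0$. Summing the increments of the Wronskian, we get
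\[ \det \big( \Phi_{b,a} w, \, \Phi^Y_{b,a} w \big) = \sum_{a < j \leq b} (V^Y_j - V_j) \psi(j) \psi'(j)~. \]
For large $E$ the sum is dominated by its last non-zero term, so it does not vanish, and $w$ is not an eigenvector of $M_Y$. Thus every eigenvector of $M_Y$ satisfies $|w_1| < |w_0|$.

An eigenvector $w$ of $M_X$ is one for which $\Phi_{a,0}^{-1} w$ and $(\Phi^X_{a,0})^{-1} w$ are proportional. The same computation to the left of $a$ shows that it satisfies $|w_0| < |w_1|$. Hence for large $E$ the matrices $M_X$ and $M_Y$ have no common eigenvector, and $R(E) \neq 0$. \qed

\end{document}
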